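\documentclass{article}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\DeclareMathOperator{\df}{def}
\newcommand{\actson}{\curvearrowright}
\newcommand{\Zt}{\mathbb{Z}_2}
\newcommand{\bom}{\overline{\omega}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]

\numberwithin{equation}{section}

\begin{document}

\title{Weak equivalence classes of positive entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study how the entropy of a measure-preserving system can vary within its weak equivalence class. Bowen proved that zero Rokhlin entropy is generic among the actions of any countably infinite group, and Ab\'ert asked whether it is generic in each weak equivalence class. We show that the answer is no. Every nonabelian free group has a free, strongly ergodic action such that all weakly equivalent actions have infinite Rokhlin entropy. For free groups of large rank we also find mixing actions of finite positive sofic entropy which minimize sofic entropy in their weak equivalence class, and which are factors of every action in that class. The examples are parity check codes. As in the theory of naive entropy, we compare the entropy of a single finite window with the number of finite models, and we use this comparison to classify the approximate factor maps from the code to itself.
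\end{abstract}

\section{Introduction.}

Measure-preserving systems can be compared exactly, by asking for a factor map, or approximately, by asking whether the finite statistics of one can be imitated in the other. The second comparison is the relation of weak containment, introduced by Kechris in \cite{Kec10} and surveyed in \cite{BK20}. For an amenable group it takes no account of entropy, since all free actions are weakly equivalent. For other groups one has Bowen's sofic entropy \cite{Bow10}, Seward's Rokhlin entropy \cite{Sew19}, and the naive entropy studied by Bowen \cite{Bow20} and Burton \cite{Bur17}. These too can often be destroyed by a small perturbation. Burton showed in \cite{Bur17} that the generic action of a free group on the Cantor set has zero naive entropy. Bowen showed in \cite{Bow16} that the generic measure-preserving action of any countably infinite group has zero Rokhlin entropy, extending theorems of Rokhlin and Rudolph.

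A nonamenable group has many weak equivalence classes, and each of them is a Polish space of actions. Ab\'ert asked whether zero Rokhlin entropy is generic in every one of these spaces. The problem is posed in \cite{Bow16}, where the answer is shown to be positive for the class of the Bernoulli shifts. In Section \ref{sec7} we show that in general it is negative, in the strongest possible way.

\begin{theorem}\label{thm1}
Let $\Gamma$ be a free group of rank $r$, where $2 \leq r \leq \infty$. There is a free, strongly ergodic $\Gamma$-system $a$ such that every $\Gamma$-system weakly equivalent to $a$ has infinite Rokhlin entropy.
\end{theorem}

Naive entropy bounds Rokhlin entropy from above for ergodic systems \cite[Proposition 2.14]{Bow20}, so we obtain the following. By contrast, zero naive entropy is generic in the space of all actions of a free group \cite{Bow16}.

\begin{corollary}
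Every nonabelian free group has a free, ergodic weak equivalence class on which naive entropy is identically infinite.
\end{corollary}

The examples are explicit. Put $k = 30$, and let $\Gamma$ be a free group with a basis containing $90$ distinct elements $s_{ij}$, where $i \in [3]$ and $j \in [k]$. Let
\begin{equation}\label{eqX}
X = \Bigl\{ x \in \Zt^{\Gamma \times [k]} : \sum_{j=1}^k x(g s_{ij}, j) = 0 \mbox{ for all } g \in \Gamma \mbox{ and } i \in [3] \Bigr\}.
\end{equation}
This is a compact group, and $\Gamma$ acts on it by $(\gamma x)(g,j) = x(\gamma^{-1} g, j)$, preserving the Haar measure $\mu$. For $1 \leq N \leq \infty$ let $a_N$ be the system $\Gamma \actson (X^N,\mu^N)$. These systems are free and mixing. We write $\preceq$ for weak containment and $h_\Sigma$ for sofic entropy.

\begin{theorem}\label{thm2}
Let $\Gamma$ be a countable free group of rank at least $90$. There is a sofic approximation $\Sigma$ to $\Gamma$ such that the following hold.
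\begin{description}
\item[(1)] If $1 \leq N \leq \infty$ and $a_N \preceq b \preceq a_\infty$, then $h_\Sigma(b) \geq h_\Sigma(a_N) = 27 N \log 2$.
\item[(2)] If $N$ is finite and $b$ is weakly equivalent to $a_N$, then $a_N$ is a factor of $b$.
\end{description}
\end{theorem}

Both theorems come from a classification of approximate solutions to the equations in (\ref{eqX}). If $\Gamma \actson (Y,\nu)$ is a system and $\phi = (\phi_1,\ldots,\phi_k): Y \to \Zt^k$ is measurable, define the \textbf{defect} of $\phi$ by
\[ \df(\phi) = \sum_{i=1}^3 \nu \Bigl( \Bigl\{ y : \sum_{j=1}^k \phi_j(s_{ij}^{-1} y) \neq 0 \Bigr\} \Bigr). \]
For $x = (x^l)_l \in X^N$ and a finitely supported $\xi \in \Zt^N$, write $\xi \cdot x = \sum_l \xi_l x^l \in X$. We say a map $X^N \to \Zt^k$ is \textbf{elementary} if it has the form $x \mapsto ((\xi \cdot x)(e,j) + c_j)_{j=1}^k$ for some such $\xi$ and some $c \in \Zt^k$.

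\begin{theorem}\label{thm3}
There is an absolute constant $C$ with the following property. If $1 \leq N \leq \infty$ and $\phi: X^N \to \Zt^k$ is a measurable map with $\df(\phi) < \epsilon$, then $\phi$ agrees with an elementary map outside a set of measure at most $C \sqrt{\epsilon}$.
\end{theorem}

The point is that $C$ does not depend on how many coordinates $\phi$ reads. One step of the proof resembles the idea behind \cite{Bur17}. The entropy of an observable on one finite window varies continuously with the system, and if it is too small then it limits the number of models on an entire sofic graph. In \cite{Bur17} this gives upper bounds for sofic entropy. We argue in the opposite direction: we first construct models, and conclude that the entropy on a certain window cannot be too small (Proposition \ref{propwindow}). We then add a sparse random codeword to the input of $\phi$. If the output changed appreciably away from that codeword, the places where it changed would form a process whose window entropy is too small.

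\subsection{Notational preliminaries.}

A $\Gamma$-system is a measure-preserving action of $\Gamma$ on a standard probability space. The identity of $\Gamma$ is $e$. We write $[n] = \{1,\ldots,n\}$ and $\Zt = \mathbb{Z}/2\mathbb{Z}$, and we add sets by taking their symmetric difference. A function on a subset of a product of finite sets is \textbf{local} if it depends on finitely many coordinates. Distances between probability measures are in total variation. Shannon entropy is denoted by $H$, and $H_2(\eta) = -\eta \log \eta - (1-\eta)\log(1-\eta)$. If $A$ is finite and $\eta \leq 1/2$, a Hamming ball of radius $\eta n$ in $A^n$ has at most
\begin{equation}\label{eqball} \exp\bigl( n (H_2(\eta) + \eta \log |A|) \bigr) \end{equation}
elements.

\subsection{Related work.}

The system $X$ is an infinite low-density parity check code in the sense of Gallager \cite{Gal62}. The closest earlier work is that of Austin, Bowen and Shriver \cite{ABS}. They computed the sofic entropy of very similar systems along random sofic approximations, and used them as counterexamples to the weak Pinsker property. Thus the example and the value of $h_\Sigma(a_1)$ are of a known kind. The new results are Theorem \ref{thm3} and its consequences for the other members of the weak equivalence class.

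Statements like Theorem \ref{thm2}(2) were proved for finite factors of strongly ergodic systems by Ab\'ert and Elek \cite{AE12}, and for distal factors by Ioana and Tucker-Drob \cite{ITD16}. Such factors have zero entropy. The word `factor' cannot be strengthened to `isomorphic', by a theorem of Tucker-Drob \cite{TD15}.

To get the constant we need in Proposition \ref{propwindow}, we count models by a first moment calculation, whereas \cite{Bur17} uses a covering argument. That calculation goes back to Bollob\'as \cite{Bol81}. See \cite{Bow10b}, \cite{BS18} and \cite{CHV20} for the resulting entropy inequalities, and \cite{Shr23} for conditional versions of the calculation. Playing a continuous deformation against a forbidden range of distances is familiar from Popa's deformation/rigidity theory \cite{Pop07} and from the overlap gap method of Gamarnik and Sudan \cite{GS17}. Section \ref{sec54} is the Fourier analysis of the linearity test from \cite{BCHKS96}.

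\section{Weak containment and entropy.}

\subsection{Weak containment.}

An \textbf{observable} on a system $\Gamma \actson (Y,\nu)$ is a measurable map $\alpha$ from $Y$ to a finite set $A$. For a finite window $F \subseteq \Gamma$, let $\alpha^F(y) = (\alpha(g^{-1}y))_{g \in F}$. The following is equivalent to the definition in \cite{Kec10}, by \cite[Lemma 8]{AW13}.

\begin{definition}
A system $a$ is \textbf{weakly contained} in a system $b$, written $a \preceq b$, if for every observable $\alpha$ on $a$, every finite $F \subseteq \Gamma$ and every $\epsilon > 0$ there is an observable $\beta$ on $b$, with values in the same set, such that the laws of $\alpha^F$ and $\beta^F$ are within $\epsilon$. We say $a$ and $b$ are \textbf{weakly equivalent} if $a \preceq b \preceq a$.
\end{definition}

When $b = a_N$ we may take $\beta$ to be local, since every observable agrees with a local one outside a set of arbitrarily small measure. A system weakly contained in a strongly ergodic system is ergodic \cite[Section 3]{BK20}.

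\subsection{Sofic entropy and Rokhlin entropy.}

The only sofic approximations we need are sequences $\Sigma = (\sigma_m)_{m=1}^\infty$ of right actions of $\Gamma$ on sets $[n_m]$, with $n_m \to \infty$, in which each $g \neq e$ fixes $o(n_m)$ points. Given a right action $\sigma$ on $[n]$ and an observable $\alpha : Y \to A$, let $\Omega(\alpha,F,\delta,\sigma)$ be the set of $w \in A^{[n]}$ such that, for uniformly random $u \in [n]$, the law of $(w(u \cdot g))_{g \in F}$ is within $\delta$ of the law of $\alpha^F$. We call such a $w$ a \textbf{model}. We use Kerr's formulation of sofic entropy \cite{Ker13}.

\begin{definition}
The \textbf{sofic entropy} of a system $b$ with respect to $\Sigma$ is
\[ h_\Sigma(b) = \sup_\psi \, \inf_{\alpha} \, \inf_{F,\delta} \, \limsup_{m \to \infty} \frac{1}{n_m} \log \bigl| \{ \kappa \circ w : w \in \Omega(\alpha,F,\delta,\sigma_m) \} \bigr|. \]
Here $\psi$ ranges over observables, and $\alpha$ ranges over observables with $\psi = \kappa \circ \alpha$ for some map $\kappa$. The \textbf{Rokhlin entropy} of an ergodic system is the infimum of the Shannon entropies of its countable generating partitions.
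\end{definition}

We will use two standard facts from \cite{Bow10} and \cite{Ker13}.

\begin{proposition}\label{propfacts}
\begin{description}
\item[(1)] If $\alpha$ is a generating observable on $b$, then
\[ h_\Sigma(b) = \inf_{F,\delta} \limsup_{m \to \infty} \frac{1}{n_m} \log |\Omega(\alpha,F,\delta,\sigma_m)|. \]
\item[(2)] The Shannon entropy of any countable generating partition for $b$ is at least $h_\Sigma(b)$.
\end{description}
\end{proposition}

\section{The parity check system.}

Until Section \ref{sec7}, the group $\Gamma$ and the system $X$ are as in (\ref{eqX}).

\subsection{Variables and checks.}

Let $T$ be the bipartite graph with a set $\Gamma \times [k]$ of \textbf{variables} and a separate set $\Gamma \times [3]$ of \textbf{checks}, in which the check $(g,i)$ is adjacent to the variables $(gs_{ij},j)$ for $j \in [k]$. Checks have degree $k$ and variables have degree $3$. Consecutive edges of a nonbacktracking path in $T$ involve different generators, so the path projects to a geodesic in the Cayley tree of $\Gamma$. In particular $T$ is a forest. For a check $c$ and a function $x$ on the variables, let $x_c \in \Zt^k$ list the values of $x$ at the neighbors of $c$. Thus $x \in X$ if and only if every $x_c$ has even weight.

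If $U$ is a finite set of checks, its \textbf{boundary} $\partial U$ is the set of variables with an odd number of neighbors in $U$. A finite set $B$ of variables defines the functional $x \mapsto \sum_{v \in B} x(v)$ on $X$. By Pontryagin duality, this identifies the dual of $X$ with the vector space $M$ of finite sets of variables modulo boundaries.

\begin{lemma}\label{lemexp}
For every finite set $U$ of checks we have $|\partial U| \geq 28|U|$. Consequently no single variable is a boundary, and for each check $c$ the law of $x_c$ under $\mu$ is uniform on the vectors of even weight.
\end{lemma}

\begin{proof}
Suppose $U$ has $q$ neighbors. Since $T$ is a forest, $30|U| \leq |U| + q$. The number of variables with exactly one neighbor in $U$ is at least $2q - 30|U| \geq 28|U|$. It follows that the only nonempty boundary contained in the neighborhood of $c$ is the whole neighborhood, and this gives the last assertion.
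\end{proof}

\begin{proposition}\label{propkoop}
For $1 \leq N \leq \infty$, the Koopman representation of $a_N$ on the functions of mean zero is a multiple of the regular representation. In particular $a_N$ is free, mixing and strongly ergodic.
\end{proposition}

\begin{proof}
Let $B$ be a finite set of variables which is not a boundary, and suppose $B + \gamma B = \partial U$. By Lemma \ref{lemexp} we have $|U| \leq |B|$. Divide $U$ into components, joining two checks when they have a common neighbor. The neighborhoods of the components are disjoint and have diameter at most $2|B|$. If the distance from $B$ to $\gamma B$ exceeded $2|B|$, the boundary of each component would lie in $B$ or in $\gamma B$, and so $B$ would be a boundary. Hence there are only finitely many possibilities for $\gamma$.

Thus nonzero elements of $M$ have finite stabilizers, which must be trivial. So $\Gamma$ permutes the nontrivial characters of $X^N$ freely, and this proves the first assertion. Mixing follows, and so does strong ergodicity because $\Gamma$ is nonamenable. Each $\gamma \neq e$ has infinite order, hence acts as a mixing transformation, and so its set of fixed points is null.
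\end{proof}

\subsection{Sparse codewords.}\label{sec32}

Let $0 \leq t \leq 1/k$. Let $p_t$ be the probability measure on $\Zt^k$ which gives mass $t/29$ to each vector of weight two and mass $1 - 15t$ to the zero vector. Under $p_t$ each coordinate is $1$ with probability $t$.

We define a random $\omega \in X$ as follows. The trees of $T$ are treated independently. In each tree choose a variable as the root, and give it the value $1$ with probability $t$. Moving away from the root, at each check $c$ draw $\omega_c$ from $p_t$ conditioned on the value already assigned to the parent of $c$. This is a tree-indexed Markov chain in which $\omega_c$ has law $p_t$ for every $c$, and its law $\rho_t$ does not depend on the roots. Hence $\rho_t$ is $\Gamma$-invariant. The measure $\rho_0$ is the point mass at $0$, and the $\rho_t$-measure of a cylinder set is continuous in $t$.

The next lemma says that $\omega$ is detected by every character, with a probability that does not depend on the character.

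\begin{lemma}\label{lemdetect}
Let $v$ be a variable and let $m \in M - \{0,v\}$. Then
\[ \rho_t \bigl( \{ \omega : \omega(v) = 0 \mbox{ and } m(\omega) = 1 \} \bigr) \geq \frac{t}{k}. \]
\end{lemma}

\begin{proof}
Take $v$ to be one of the roots. Represent $m$ by a set $B$ for which the sum of the depths of its elements is minimal. There is no check all of whose children lie in $B$, since adding the boundary of that check would decrease the sum.

Suppose first that $B$ does not consist of roots. Let $w \in B$ have maximal depth and let $c$ be its parent. Some child $w'$ of $c$ is not in $B$, and all descendants of $c$ which lie in $B$ are children of $c$. Condition on the values of $\omega$ at all variables which are not descendants of $c$. These include $v$ and the parent of $c$. If the parent has the value $1$, then exactly one child has the value $1$. It is $w$ or $w'$ with probability $1/29$ each, and these two outcomes give different values of $m(\omega)$. If the parent has the value $0$, then $\omega_c$ is zero with probability at least $1/2$ and is supported on $\{w,w'\}$ with probability at least $t/29$. Again these outcomes give different values of $m(\omega)$. So $m(\omega) = 1$ with conditional probability at least $t/29$, and the required probability is at least $(1-t)t/29 \geq t/k$.

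Otherwise $B$ contains a root other than $v$. The values at the roots are independent, so the required probability is at least $(1-t)t \geq t/k$.
\end{proof}

\section{Finite models.}

\subsection{Choosing the permutations.}

In this subsection we construct random actions of $\Gamma$ on $[n]$ which carry a model of $\rho_t$. Fix a rational $t \in [0,1/k]$. Let $\lambda_t$ be the law of a label consisting of $k$ bits, each equal to $1$ with probability $t$, and three vectors with law $p_t$, all independent. We consider only those $n$ for which $n\lambda_t$ is integer valued. For such $n$, fix labels
\[ \bigl( \omega_n(u,1),\ldots,\omega_n(u,k); \ \bom_n(u,1),\bom_n(u,2),\bom_n(u,3) \bigr), \qquad u \in [n], \]
whose empirical distribution is exactly $\lambda_t$. Choose $\sigma_{ij}$ uniformly from the permutations of $[n]$ which satisfy
\begin{equation}\label{eqplant} \omega_n(\sigma_{ij}(u),j) = \bom_n(u,i)_j \quad \mbox{ for all } u \in [n]. \end{equation}
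Such permutations exist, since each side of (\ref{eqplant}) takes the value $1$ exactly $tn$ times. For each remaining basis element of $\Gamma$ choose a uniformly random permutation. All these choices are independent. They define a right action of $\Gamma$ on $[n]$ with $u \cdot s_{ij} = \sigma_{ij}(u)$.

Let $T_n$ be the graph with variables $[n] \times [k]$ and checks $[n] \times [3]$, in which the check $(u,i)$ is adjacent to the variables $(u \cdot s_{ij},j)$. Boundaries are defined as in $T$. Call the three sets $[n] \times \{i\}$ of checks the \textbf{classes}. The boundary of a class is the set of all variables. Let $X_n \subseteq \Zt^{[n] \times [k]}$ be the space of functions with even weight at every check. Then $\omega_n \in X_n$ and
\begin{equation}\label{eqdim} |X_n| \geq 2^{27n}. \end{equation}
For $z \in X_n$ and $u \in [n]$ define $z^u \in X$ by $z^u(g,j) = z(u \cdot g, j)$, and define $z^u \in X^N$ coordinatewise for $z \in X_n^N$. Note that $z^{u \cdot g} = g^{-1} z^u$.

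\subsection{Sets of checks with small boundary.}

\begin{lemma}\label{lemrank}
Fix an integer $L \geq 0$. With probability tending to $1$, every set $U$ of checks in $T_n$ with $|\partial U| \leq L$ differs from a union of classes in at most $3L$ checks.
\end{lemma}

\begin{proof}
Write $U_i = \{u : (u,i) \in U\}$ and $\ell(U) = \max_i \min(|U_i|, n - |U_i|)$. We must show that $|\partial U| \leq L$ implies $\ell(U) \leq L$.

Fix $U$ with $\ell = \ell(U) \geq 1$, and fix a set $B$ of variables. Choose $i$ and $Z \in \{U_i, [n] - U_i\}$ with $|Z| = \ell$. Let $Z_j = \{u \in Z : \bom_n(u,i)_j = 0\}$. The vectors $\bom_n(u,i)$ have weight at most two, so $\sum_j |Z - Z_j| \leq 2\ell$. Hence $|Z_j| \geq \ell/2$ for at least $27$ values of $j$.

Condition on the permutations $\sigma_{i'j}$ with $i' \neq i$. The equation $\partial U = B$ then prescribes $\sigma_{ij}(Z)$, and hence $\sigma_{ij}(Z_j)$, for every $j$. The sets $\sigma_{ij}(Z_j)$ are independent, and each is a uniformly random subset of size $|Z_j|$ in a set of size $(1-t)n$. Since $n/\ell \geq 2$ and $t \leq 1/30$, for the $27$ values of $j$ found above we have
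\[ \binom{(1-t)n}{|Z_j|} \geq \left( \frac{(1-t)n}{\ell} \right)^{\ell/2} \geq \left( \frac{n}{\ell} \right)^{\ell/3}. \]
So $\partial U = B$ with probability at most $(n/\ell)^{-9\ell}$. The number of sets $U$ with $\ell(U) = \ell$ is at most $8 (\mathrm{e} n/\ell)^{3\ell} \leq 8 (n/\ell)^{15\ell/2}$. Therefore the probability that the lemma fails is at most
\[ 8 (kn+1)^L \sum_{L < \ell \leq n/2} \left( \frac{n}{\ell} \right)^{-3\ell/2}. \]
The function $\ell \mapsto \ell \log(n/\ell)$ is concave, so for large $n$ the first term of the sum is the largest. The bound is thus $O(n^{L+1 - 3(L+1)/2})$, which tends to $0$.
\end{proof}

\subsection{Local convergence.}

\begin{lemma}\label{lemlocal}
Let $N$ be finite. Given the permutations, let $z$ be uniformly random in $X_n^N$. Then for every local function $\Phi: X \times X^N \to \mathbb{R}$ we have
\[ \frac{1}{n} \sum_{u \in [n]} \Phi(\omega_n^u, z^u) \longrightarrow \int \Phi \, d(\rho_t \times \mu^N) \]
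in probability. Moreover, for each $g \neq e$ the proportion of points fixed by $g$ tends to $0$ in probability.
\end{lemma}

\begin{proof}
Let $u_1$ and $u_2$ be uniform in $[n]$, independent of each other and of everything else. We show that the joint law of $(\omega_n^{u_1},z^{u_1})$ and $(\omega_n^{u_2},z^{u_2})$ converges to $(\rho_t \times \mu^N)^2$. This gives the limits of the first two moments of the average, and hence the first assertion.

Let $F$ be a finite subtree of the Cayley tree containing $e$. Reveal the points $u_l \cdot g$, for $g \in F$ and $l = 1,2$, one at a time, moving away from $e$. Suppose no point has been repeated so far. When we cross an edge labeled $s_{ij}$ in either direction, (\ref{eqplant}) prescribes one bit of the label of the new point. The new point is uniform among the points having that bit, with boundedly many exceptions, and the number of such points is proportional to $n$. For the other generators no bit is prescribed. So with probability $1 - O(1/n)$ all the points are distinct, which proves the last assertion of the lemma. Moreover, up to an error $O(1/n)$, each new label is drawn from $\lambda_t$ conditioned on the prescribed bit.

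The label of $u_l \cdot g$ assigns values to the $k+3$ vertices of $T$ over $g$, and these values are independent under $\lambda_t$. Since nonbacktracking paths in $T$ project to geodesics, these vertices lie in distinct trees, and the part of each tree lying over $F$ is connected. Thus each step extends the Markov chain of Section \ref{sec32} along at most one edge of $T$, and starts it afresh in the new trees. It follows that the law of $(\omega_n^{u_1},\omega_n^{u_2})$ converges to $\rho_t^2$.

Now let $B_1$ and $B_2$ be finite sets of variables of $T$, not both boundaries, and put $L = |B_1| + |B_2|$. The maps $g \mapsto u_l \cdot g$ define a locally bijective graph homomorphism from the disjoint union of two copies of $T$ to $T_n$. With probability tending to $1$ it is injective on the $(6L+1)$-neighborhood of $B_1 \sqcup B_2$, and the conclusion of Lemma \ref{lemrank} holds. We claim that in this case, for large $n$, the image $B$ of $B_1 \sqcup B_2$ is not a boundary in $T_n$.

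Suppose $B = \partial U$. Write $U$ as the sum of a union of classes and a set $U'$ with $|U'| \leq 3L$. The number of classes is even, since otherwise $|\partial U| \geq kn - 3kL > L$. Hence $B = \partial U'$. A component of $U'$ with no neighbor in $B$ has empty boundary and may be discarded. The remaining checks are within distance $6L$ of $B$. They lift to a set of checks with boundary $B_1 \sqcup B_2$, which is a contradiction.

A set of variables which is not a boundary defines a nontrivial character of $X_n$. Hence for each nontrivial character of $X^N \times X^N$, its conditional expectation at $(z^{u_1},z^{u_2})$, given $u_1$, $u_2$ and the permutations, vanishes with probability tending to $1$. So in the limit $(z^{u_1},z^{u_2})$ has Haar distribution and is independent of $(\omega_n^{u_1},\omega_n^{u_2})$.
\end{proof}

\subsection{Controlling the entropy of a window.}

In this subsection we show that a process which can be read from $\omega$ and $x$ must have large entropy on the window formed by one check. Let $v_j$ be the variable $(e,j)$ and let $c_i$ be the check $(e,i)$.

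\begin{proposition}\label{propwindow}
Let $N$ be finite, let $0 \leq t \leq 1/k$, and let $\beta_1,\ldots,\beta_k : X \times X^N \to \Zt$ be local. Draw $(\omega,x)$ from $\rho_t \times \mu^N$, and put $\beta(g,j) = \beta_j(g^{-1}\omega, g^{-1}x)$. Then
\begin{equation}\label{eqwindow} \sum_{i=1}^3 H(\beta_{c_i} \mid \omega_{c_i}) \geq 2 \sum_{j=1}^k H(\beta(v_j) \mid \omega(v_j)). \end{equation}
\end{proposition}

\begin{proof}
Both sides are continuous in $t$, so we may assume that $t$ is rational. A \textbf{coloring} is a pair of functions $w: [n] \times [k] \to \Zt$ and $\overline{w}: [n] \times [3] \to \Zt^k$. It is \textbf{compatible} if $\overline{w}(u,i)_j = w(\sigma_{ij}(u),j)$ for all $u$, $i$ and $j$. Its \textbf{type} $\tau$ is the list of the empirical laws, over $u \in [n]$, of the $k$ pairs $(w(u,j),\omega_n(u,j))$ and the three pairs $(\overline{w}(u,i),\bom_n(u,i))$. For these laws, let $H_j(\tau)$ and $\overline{H}_i(\tau)$ be the conditional entropies of the first coordinate given the second. Put
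\[ \Theta(\tau) = \sum_{i=1}^3 \overline{H}_i(\tau) - 2 \sum_{j=1}^k H_j(\tau). \]

The number of colorings of type $\tau$ is at most $\exp( n \sum_j H_j(\tau) + n \sum_i \overline{H}_i(\tau) )$. Fix one of them. The random function $\sigma_{ij}(u) \mapsto \overline{w}(u,i)_j$ is uniformly distributed among the functions on $[n]$ having a certain joint empirical law with $\omega_n(\cdot,j)$. It can equal $w(\cdot,j)$ only if that law is the one listed in $\tau$. In that case the number of such functions is a product of two binomial coefficients, and is at least $(n+1)^{-2} \exp(nH_j(\tau))$. The $3k$ permutations are independent, so the expected number of compatible colorings of type $\tau$ is at most
\[ (n+1)^{6k} \exp( n \Theta(\tau) ). \]

Let $\tau_0$ be the list of the corresponding laws for $(\beta,\omega)$, and suppose $\Theta(\tau_0) < 0$. The function $\Theta$ is continuous and there are only polynomially many types. So there is a neighborhood of $\tau_0$ which, with probability tending to $1$, contains the type of no compatible coloring. On the other hand, $w(u,j) = \beta_j(\omega_n^u,z^u)$ determines a compatible coloring, and by Lemma \ref{lemlocal} its type converges to $\tau_0$ in probability. This contradiction proves (\ref{eqwindow}).
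\end{proof}

\section{Proof of Theorem \ref{thm3}.}

\subsection{Choosing parameters.}

In this section the constants implicit in the notation $O(\cdot)$ are absolute. By enlarging $C$ we may assume that $\epsilon$ is smaller than any given absolute constant. After changing $\phi$ on a set of measure less than $\epsilon$, we may assume that $\phi$ is local and still satisfies $\df(\phi) < \epsilon$. It then depends on finitely many copies of $X$, so we may assume that $N$ is finite. Let $\epsilon_1$, $\epsilon_2$ and $\epsilon_3$ be the three terms in the definition of $\df(\phi)$. Put $\delta = 4\epsilon$, and assume that $\sqrt{\delta} \leq 1/k$.

\subsection{Perturbing by a sparse codeword.}

In this subsection we show that adding a sparse codeword to $x$ rarely changes $\phi$ away from the support of that codeword. Fix $\xi \in \Zt^N$. For $\omega \in X$ and $x \in X^N$, write $x + \xi\omega = (x^l + \xi_l \omega)_{l=1}^N$. Let $\beta_j(\omega,x)$ be the indicator of the event
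\[ \omega(v_j) = 0 \quad \mbox{ and } \quad \phi_j(x + \xi\omega) \neq \phi_j(x). \]
Let $D_j(t)$ be the probability of this event under $\rho_t \times \mu^N$, and let $D(t) = \sum_j D_j(t)$.

\begin{lemma}\label{lemgap}
If $\epsilon$ is smaller than a suitable absolute constant, then $D(\sqrt{\delta}) \leq \delta$.
\end{lemma}

\begin{proof}
Suppose not. Since $\phi$ is local, $D$ is continuous, and clearly $D(0) = 0$. So there is $t \leq \sqrt{\delta}$ with $D(t) = \delta$. We show that (\ref{eqwindow}) fails for this $t$.

Write $R = \log(1/\delta)$ and $D_j = D_j(t)$. Since $D_j \leq \delta$, we have
\[ H(\beta(v_j) \mid \omega(v_j)) = (1-t) H_2\left( \frac{D_j}{1-t} \right) \geq D_j \log \frac{1-t}{\delta} \geq D_j (R - \log 2). \]
Hence the right side of (\ref{eqwindow}) is at least
\begin{equation}\label{eqlower} 2 \delta R - O(\delta). \end{equation}

Now fix $i$ and write $c = c_i$. Let $E$ be the event that $\omega_c \neq 0$, which has probability $15t \leq 15\sqrt{\delta}$. Let $q_1$ be the probability that $\beta_c \neq 0$ and $E$ occurs. Let $q_0$ be the probability that $\beta_c \neq 0$ and $E$ does not occur. By invariance the expected weight of $\beta_c$ is $\delta$, and in particular $q_0 + q_1 \leq \delta$. Outside $E$ we have
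\[ \beta_c = \bigl( \phi_j(s_{ij}^{-1}(x + \xi\omega)) + \phi_j(s_{ij}^{-1}x) \bigr)_{j=1}^k. \]
Both $x$ and $x + \xi\omega$ have law $\mu^N$. So the probability that $\beta_c$ has weight one and $E$ does not occur is at most $2\epsilon_i$. Therefore
\begin{equation}\label{eqweight} q_1 + 2q_0 \leq \delta + 2\epsilon_i. \end{equation}

A random element of $\Zt^k$ which is nonzero with probability $q$ has entropy at most $q \log(2^k \mathrm{e}/q)$. We apply this conditionally on $E$ and on its complement. Using $q \log(\delta/q) \leq \delta$ and then (\ref{eqweight}), we obtain
\begin{align*}
H(\beta_c \mid \omega_c) \leq H(\beta_c \mid \mathbf{1}_E) & \leq q_1 \log \frac{15 \cdot 2^k \mathrm{e} \sqrt{\delta}}{q_1} + q_0 \log \frac{2^k \mathrm{e}}{q_0} \\
& \leq \left( \frac{q_1}{2} + q_0 \right) R + O(\delta) \\
& \leq \left( \frac{\delta}{2} + \epsilon_i \right) R + O(\delta).
\end{align*}
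Since $\epsilon_1 + \epsilon_2 + \epsilon_3 < \delta/4$, the left side of (\ref{eqwindow}) is at most $\frac{7}{4} \delta R + O(\delta)$. Comparison with (\ref{eqlower}) gives $R = O(1)$, which is false when $\epsilon$ is small enough.
\end{proof}

\subsection{Reducing to one coordinate.}

In this subsection we show that $\phi_j$ is nearly a function of $x(v_j) = (x^l(v_j))_l \in \Zt^N$. The characters $\chi_m$ of $X^N$ are indexed by $m = (m_l)_l \in M^N$. Writing $\xi \cdot m = \sum_l \xi_l m_l \in M$, we have
\[ \chi_m(x + \xi\omega) = (-1)^{(\xi \cdot m)(\omega)} \chi_m(x). \]
Fix $j$, let $f = (-1)^{\phi_j}$ and let $t = \sqrt{\delta}$. Applying Parseval's identity to $f(x + \xi\omega) - f(x)$ for each fixed $\omega$, we find
\[ D_j(t) = \sum_{m \in M^N} \hat{f}(m)^2 \, \rho_t \bigl( \{ \omega : \omega(v_j) = 0 \mbox{ and } (\xi \cdot m)(\omega) = 1 \} \bigr). \]
So Lemmas \ref{lemdetect} and \ref{lemgap} imply that
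\begin{equation}\label{eqfourier} \sum_{m \, : \, \xi \cdot m \notin \{0,v_j\}} \hat{f}(m)^2 \leq k \sqrt{\delta} \end{equation}
for every $\xi \in \Zt^N$. If $m \notin \{0,v_j\}^N$, then $\xi \mapsto \xi \cdot m$ is a nonzero linear map into $M/\{0,v_j\}$, and so it is nonzero for at least half of all $\xi$. Averaging (\ref{eqfourier}) over $\xi$ gives
\[ \bigl\| f - \mathbb{E}[f \mid x(v_j)] \bigr\|_2^2 = \sum_{m \notin \{0,v_j\}^N} \hat{f}(m)^2 \leq 2k\sqrt{\delta}. \]
Taking the sign of the conditional expectation, we obtain $\theta_j : \Zt^N \to \Zt$ such that
\begin{equation}\label{eqone} \mu^N \bigl( \{ x : \phi_j(x) \neq \theta_j(x(v_j)) \} \bigr) \leq 2k\sqrt{\delta}. \end{equation}

\subsection{Conclusion.}\label{sec54}

Let $y_j = x(s_{1j},j) \in \Zt^N$. By Lemma \ref{lemexp}, the tuple $(y_1,\ldots,y_k)$ is uniformly distributed subject to $\sum_j y_j = 0$. By (\ref{eqone}), we have $\sum_j \theta_j(y_j) = 0$ except with probability at most $\eta = \epsilon + 2k^2\sqrt{\delta}$. We may assume that $\eta < 1/2$.

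Let $b_j(\xi)$ be the Fourier coefficients of $(-1)^{\theta_j}$ on $\Zt^N$, and put $P(\xi) = \prod_j |b_j(\xi)|$. Then
\[ 1 - 2\eta \leq \mathbb{E} \prod_{j=1}^k (-1)^{\theta_j(y_j)} = \sum_\xi \prod_{j=1}^k b_j(\xi) \leq \max_\xi P(\xi)^{1 - 2/k} \sum_\xi P(\xi)^{2/k}. \]
By the inequality of arithmetic and geometric means, the last sum is at most $\frac{1}{k}\sum_j \sum_\xi b_j(\xi)^2 = 1$. Hence there is $\xi$ with $P(\xi) \geq (1-2\eta)^2 \geq 1 - 4\eta$. For this $\xi$ we have $|b_j(\xi)| \geq 1 - 4\eta$ for every $j$. So $\theta_j(y)$ differs from $\xi \cdot y$ by a constant for all but a proportion $2\eta$ of $y \in \Zt^N$. Together with (\ref{eqone}), this shows that $\phi$ agrees with an elementary map outside a set of measure $k(2\eta + 2k\sqrt{\delta}) = O(\sqrt{\epsilon})$. Theorem \ref{thm3} follows. \qed

\section{Proof of Theorem \ref{thm2}.}

Let $K$ consist of $e$ and the generators $s_{ij}$. The defect of an observable $\phi$ depends only on the law of $\phi^K$, and changes by at most $3\epsilon$ if that law changes by $\epsilon$. For finite $N$, let $\alpha_N : X^N \to (\Zt^k)^N$ be the generating observable $\alpha_N(x) = (x^l(e,\cdot))_{l=1}^N$. Each of its $N$ components has defect zero.

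\subsection{Choosing the sofic approximation.}

We use the random actions with $t = 0$. There are only countably many group elements and countably many characters of the groups $X^N$. So by Lemma \ref{lemlocal}, Lemma \ref{lemrank} with $L = 0$, and a diagonal argument, we can choose a deterministic sofic approximation $\Sigma$ with the following two properties. We suppress the index of the sequence, writing $\sigma$ for the action and $n$ for the size of the set.
\begin{description}
\item[(a)] For every finite $N$ and every local $\Phi : X^N \to \mathbb{R}$, if $z$ is uniform in $X_n^N$ then $\frac{1}{n}\sum_u \Phi(z^u)$ converges in probability to $\int \Phi \, d\mu^N$.
\item[(b)] Every set of checks in $T_n$ with empty boundary is a union of classes. Consequently $|X_n| \leq 2^{27n+3}$.
\end{description}

Let $N$ be finite. An element of $\Omega(\alpha_N,K,\delta,\sigma)$ consists of $N$ functions on the variables of $T_n$. For all but $\delta n$ points $u$, they all have even weight at the three checks $(u,i)$. The map which records their parities at all checks is linear with kernel $X_n^N$. So by (b) and (\ref{eqball}), for $\delta \leq 1/2$ we have
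\[ |\Omega(\alpha_N,K,\delta,\sigma)| \leq 2^{(27n+3)N} \exp \bigl( n (H_2(\delta) + 3N\delta \log 2) \bigr). \]
By Proposition \ref{propfacts}(1) it follows that $h_\Sigma(a_N) \leq 27N\log 2$.

\subsection{Counting models.}

In this subsection we show that $a_N \preceq b \preceq a_\infty$ implies $h_\Sigma(b) \geq 27N\log 2$. Taking $b = a_N$ then completes the proof of part (1). Since each $a_N$ is a factor of $a_\infty$, it suffices to consider finite $N$.

Let $\epsilon > 0$ be small enough that $\epsilon$ and $\eta = NC\sqrt{\epsilon}$ are both less than $1/4$. As $a_N \preceq b$, there is an observable $\psi$ on $b$ such that the law of $\psi^K$ is within $\epsilon/8$ of the law of $\alpha_N^K$. Let $\alpha$ be any observable on $b$ with $\psi = \kappa \circ \alpha$. Let $F \supseteq K$ be finite and let $0 < \delta < \epsilon/8$. As $b \preceq a_\infty$, there is a local observable $\beta$ on $X^\infty$ such that the law of $\beta^F$ is within $\delta/2$ of the law of $\alpha^F$.

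Write $\kappa \circ \beta = (\phi^1,\ldots,\phi^N)$. The law of $(\kappa \circ \beta)^K$ is within $\epsilon/4$ of the law of $\alpha_N^K$, so $\df(\phi^l) < \epsilon$ for each $l$. By Theorem \ref{thm3} there are finitely supported vectors $\xi^1,\ldots,\xi^N$ and constants $c^l_j$ such that, outside a set of measure at most $\eta$,
\begin{equation}\label{eqaffine} \phi^l_j(x) = (\xi^l \cdot x)(e,j) + c^l_j \quad \mbox{ for all } l \mbox{ and } j. \end{equation}
The vectors $\xi^l$ are linearly independent. Otherwise some nonempty sum of the bits $\phi^l_1$ would be constant outside a set of measure $\eta$, whereas its law is within $\epsilon/4$ of that of a fair bit.

Choose a finite $N'$ such that $\beta$ and the $\xi^l$ involve only the first $N'$ copies of $X$, and let $z$ be uniform in $X_n^{N'}$. Define
\[ w(u) = \beta(z^u) \quad \mbox{ and } \quad \zeta(u) = \bigl( (\xi^l \cdot z)(u,j) + c^l_j \bigr)_{l,j}. \]
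By (a) and (\ref{eqaffine}), with probability tending to $1$ we have $w \in \Omega(\alpha,F,\delta,\sigma)$ and $\kappa \circ w$ differs from $\zeta$ in at most $2\eta n$ places. Since the $\xi^l$ are linearly independent, $\zeta$ is uniformly distributed on a translate of $X_n^N$. So for large $n$, at least half of this translate lies within Hamming distance $2\eta n$ of the set $\{\kappa \circ w : w \in \Omega(\alpha,F,\delta,\sigma)\}$. By (\ref{eqdim}) and (\ref{eqball}), that set has at least
\[ \frac{1}{2} \, 2^{27Nn} \exp\bigl( -n (H_2(2\eta) + 2\eta kN \log 2) \bigr) \]
elements. This bound does not depend on $\alpha$, $F$ or $\delta$. Therefore
\[ h_\Sigma(b) \geq 27N\log 2 - H_2(2\eta) - 2\eta kN\log 2, \]
and we let $\epsilon$ tend to $0$.

\subsection{Constructing the factor map.}

In this subsection we prove part (2). Let $N$ be finite and let $b$ be a system on $(Y,\nu)$ which is weakly equivalent to $a_N$. Choose observables $\psi_m$ on $b$ such that, for each finite $F$, the law of $\psi_m^F$ converges to the law of $\alpha_N^F$. We claim that the sequence $(\psi_m)$ is totally bounded in the complete metric $\nu(\{\psi \neq \psi'\})$.

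Let $Q$ be the number of $N$-tuples of elementary maps on $X^N$, which is finite. Given $\epsilon > 0$, consider any $Q+1$ terms of the sequence, late enough that all their components have defect less than $\epsilon/2$. Since $b \preceq a_N$, we can find $Q+1$ observables on $X^N$ whose joint law on the window $K$ is within $\epsilon/8$ of theirs. By Theorem \ref{thm3}, each of the new observables is within $NC\sqrt{\epsilon}$ of a tuple of elementary maps. Two of them are close to the same tuple. Hence two of the original $Q+1$ terms are within $2NC\sqrt{\epsilon} + \epsilon$ of each other, which proves the claim.

Let $\psi$ be the limit of a subsequence. Then $\psi^F$ has the same law as $\alpha_N^F$ for every finite $F$. Thus $y \mapsto (\psi(g^{-1}y))_{g \in \Gamma}$ is a factor map from $b$ to $a_N$. Theorem \ref{thm2} follows. \qed

\section{Proof of Theorem \ref{thm1}.}\label{sec7}

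If the rank is at least $90$, take $a = a_\infty$. This system is free and strongly ergodic by Proposition \ref{propkoop}. A weakly equivalent system is ergodic, and by Theorem \ref{thm2}(1) and Proposition \ref{propfacts}(2) it has no generating partition of finite entropy. It remains to treat a free group $\Gamma$ of rank $r$ with $2 \leq r < 90$.

\subsection{Inducing from a subgroup.}

Choose a homomorphism from $\Gamma$ onto the symmetric group on $90$ letters, and let $\Lambda$ be the stabilizer of a letter. Then $\Lambda$ is free of rank $1 + 90(r-1) \geq 91$, and it has exactly two orbits on $\Gamma/\Lambda$. Let $a_\infty$ now denote the $\Lambda$-system constructed above, and let $a$ be the induced $\Gamma$-system. Its space $Z$ is partitioned into $90$ translates of a $\Lambda$-invariant set $Z_0$, on which $\Lambda$ acts as $a_\infty$.

The system $a$ is free. By Proposition \ref{propkoop}, its Koopman representation is the sum of $\ell^2(\Gamma/\Lambda)$ and a multiple of the regular representation. So $a$ is strongly ergodic. For the same reason, a set which is almost $\Lambda$-invariant is close to one of the four $\Lambda$-invariant sets $\emptyset$, $Z_0$, $Z - Z_0$ and $Z$. Hence the following holds.
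\begin{description}
\item[$(\ast)$] For every $\eta > 0$ there are $\epsilon > 0$ and a finite $F \subseteq \Lambda$ with the following property. If the measure of a set $A$ is within $\epsilon$ of $1/90$, and $A \triangle gA$ has measure less than $\epsilon$ for all $g \in F$, then $A \triangle Z_0$ has measure less than $\eta$.
\end{description}

\subsection{Conclusion.}

Let $b$ be a system on $(Y,\nu)$ which is weakly equivalent to $a$. It is ergodic because $a$ is strongly ergodic. Choose sets $A_m \subseteq Y$ such that, on every finite window, the law of $\mathbf{1}_{A_m}$ converges to the law of $\mathbf{1}_{Z_0}$. Since $b \preceq a$, any two late terms of this sequence can be imitated jointly in $Z$, and by $(\ast)$ both imitations are close to $Z_0$. So $(A_m)$ is a Cauchy sequence. Its limit $Y_0$ is $\Lambda$-invariant, and $Y$ is partitioned into $90$ translates of $Y_0$. Imitating a set $A \subseteq Y$ jointly with $Y_0$ shows in the same way that $(\ast)$ holds in $Y$, with $Y_0$ in place of $Z_0$.

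Let $b_0$ be the $\Lambda$-system on $Y_0$ with the normalized measure. Given an observable on $Y_0$, extend it to $Y$ using one new symbol, and imitate the extension in $Z$ on a large finite subset of $\Lambda$. By $(\ast)$, the set where the imitation avoids the new symbol is close to $Z_0$. After a modification on a set of small measure, its restriction to $Z_0$ imitates the original observable. Thus $b_0 \preceq a_\infty$. Exchanging the roles of $Y$ and $Z$ gives $a_\infty \preceq b_0$.

Suppose $b$ has a generating partition $\mathcal{P}$ of finite entropy. Let $S$ be a set of representatives for $\Gamma/\Lambda$. Then $\bigvee_{g \in S} g^{-1}\mathcal{P}$ has finite entropy and generates under $\Lambda$. Its restriction to $Y_0$ is a generating partition for $b_0$ of finite entropy. This contradicts the case of rank at least $90$, and Theorem \ref{thm1} follows. \qed

\end{document}
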